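\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\prim}{prim}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
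\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{section}

\title[Hypersurfaces with small monodromy]{Maximal families of hypersurfaces with small monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a family of smooth hypersurfaces of degree $d$ in $\Ps^{n+1}$ has full orthogonal or symplectic monodromy, up to a small summand of positive coniveau, if its codimension is at most a fixed fraction of the dimension of the space of all hypersurfaces. This gives an explicit Noether--Lefschetz theorem for arbitrary Hodge tensors. For $n$ even and $d$ large, the largest family with non-maximal monodromy consists of the hypersurfaces containing an $n/2$-plane. For $n$ odd, the least codimension of such a family has order $d^{(n+3)/2}$. For large $n$ and $d$ the same bounds apply to the Zariski closure of the set of hypersurfaces with good reduction outside finitely many primes.
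\end{abstract}

\maketitle

\section{Introduction}
Fix $n\geq 1$. Let $S=\C[x_0,\dots,x_{n+1}]$ and let $U\subset S_d$ be the set of polynomials $f$ for which $X_f=V(f)$ is smooth. The dimension of $U$ is asymptotic to $d^{n+1}/(n+1)!$. The groups $H^n(X_f,\Q)_{\prim}$ form a variation of Hodge structures $H$ on $U$. By a \emph{family} we mean a smooth irreducible locally closed subvariety $Z\subset U$. We write $G_Z$ for the identity component of the Zariski closure of the monodromy group of $H|_Z$. The monodromy is called \emph{maximal} if $G_Z=\SO(H)$ for $n$ even, or $G_Z=\Sp(H)$ for $n$ odd. For $d\geq4$ this is the case when $Z$ is open in $U$ \cite{Beau, WeilII}. We ask how large a family with non-maximal monodromy can be, and what $G_Z$ looks like when $Z$ is large.

Most of what is known concerns one reason for the monodromy to drop, namely a Hodge class in $H$. Green \cite{GreenF} and Voisin \cite{VoiPre} showed that the largest family of surfaces of degree $d\geq5$ with such a class consists of the surfaces containing a line. Otwinowska \cite{OtwHil, OtwBig} extended this to all even dimensions, for $d$ large. Kloosterman \cite{Klo} applied her results to hyperplane sections in order to find the largest family of nodal hypersurfaces with defect. These proofs bound the Hilbert function of a Gorenstein ideal attached to the class.

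The monodromy also drops when $H$ splits, acquires endomorphisms, or acquires a Hodge class in any tensor power. Baldi, Klingler and Ullmo \cite{BKU} proved that, for $n\geq 3$ and $d\geq6$, the part of this \emph{tensorial Hodge locus} on which the periods vary is a proper algebraic subset. Their theorem does not bound its codimension. Adhihetty \cite{Adh} recently showed that for surfaces of degree $5$ and $6$ there is no strict special subvariety of codimension less than $h^{2,0}$ with generic Picard number one. For linear systems of hypersurfaces through a fixed subvariety, the monodromy was studied by Otwinowska and Saito \cite{OS} and by Di Gennaro and Franco \cite{DGF}.

Our main result applies to every family whose codimension is a small fraction of $\dim U$. A class on $X$ is \emph{supported} on a closed subset $W$ if it restricts to zero on $X\setminus W$.

\begin{theorem}\label{thmMain}
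There are constants $\epsilon>0$ and $C$, depending only on $n$, with the following property. Let $d\geq 4$ and let $Z\subset U$ be a family of codimension $c\leq\epsilon d^{n+1}$. Then $H|_Z$ is an orthogonal sum $A\oplus B$ of rational variations of Hodge structures such that:
\begin{enumerate}
\item $G_Z$ is the product of $\SO(A)$ \textup{(}$n$ even\textup{)} or $\Sp(A)$ \textup{(}$n$ odd\textup{)} and a subgroup of $\GL(B)$.
\item $\rank B\leq Cc$.
\item Let $j$ be an integer with $n/2<j\leq n$ and $c\leq\epsilon d^{j+1}$. For $f$ in a dense analytic open subset of $Z$, the fibre $B_f$ is supported on an algebraic subset of $X_f$ of dimension at most $j-1$. In particular, $B^{p,q}=0$ for $p\geq j$.
\end{enumerate}
\end{theorem}

One can always take $j=n$, so $A$ contains $H^{n,0}$. The exponent $j+1$ is optimal for every $j$, see Example~\ref{exCone} and Remark~\ref{rmkHalf}. For curves and surfaces we obtain:

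\begin{corollary}\label{corLow}
There is an $\epsilon>0$ such that the following holds for $d\geq 4$. Every family of plane curves of codimension at most $\epsilon d^2$ has maximal monodromy. For every family of surfaces of codimension at most $\epsilon d^3$, the group $G_Z$ is the special orthogonal group of the transcendental lattice of a very general member.
\end{corollary}

The theorem also bounds the size of the families with non-maximal monodromy.

\begin{theorem}\label{thmLargest}
Let $d$ be sufficiently large with respect to $n$, and let $Z$ be a family with non-maximal monodromy, for instance the smooth locus of a component of the tensorial Hodge locus.
\begin{enumerate}
\item If $n=2k$ then $\codim Z\geq\binom{d+k}{k}-(k+1)^2$. Equality holds if and only if $Z$ is dense in the locus of hypersurfaces containing a $k$-plane.
\item If $n=2k+1$ then $\codim Z>\epsilon d^{k+2}$. There is such a family of codimension $\binom{d+k+2}{k+2}$.
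\end{enumerate}
\end{theorem}

In odd dimension we determine only the order of the least codimension, and not the extremal family.

Lawrence and Venkatesh \cite{LV} proved that, for large $n$ and $d$, the hypersurfaces with good reduction outside a finite set of primes are not Zariski dense. They suggested repeating their argument on the Zariski closure, which requires knowing the monodromy of that closure. Theorem~\ref{thmLargest} supplies this in a large range.

\begin{corollary}\label{corInt}
Let $n$ be sufficiently large and let $d$ be sufficiently large with respect to $n$. Let $\Sigma$ be a finite set of primes. The Zariski closure of the set of degree $d$ hypersurfaces in $\Ps^{n+1}$ which are smooth over $\Z[1/\Sigma]$ has codimension at least $\binom{d+k}{k}-(k+1)^2$ if $n=2k$, and at least $\epsilon d^{k+2}$ if $n=2k+1$.
\end{corollary}

The idea of the proof is as follows. The Lie algebra of $G_Z$ contains the operators of multiplication by the tangent space $T$ of $Z$ in the Jacobian ring. Suppose that $H^{n,0}=S_{d-n-2}$ splits into two large pieces which these operators keep apart. As in the symmetrizer lemma \cite{DG}, we pass from multiplication by $T$ to multiplication by two forms of much smaller degree, for which the Jacobian ideal is almost negligible. The splitting then contradicts the Brunn--Minkowski inequality. Hence there is one dominant irreducible summand $A$. A dimension count leaves, besides the standard representations, only tensor products and tensor squares. These would produce more zero divisors than a Jacobian ring can have. The general plan of combining indecomposability of the infinitesimal variation with representation theory is used by Landesman, Litt and Sawin \cite{LLS} and in \cite{Adh}. To control the remaining summand $B$ we follow the method of Otwinowska \cite{OtwVar}, with estimates that remain valid in our range of codimensions.

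Section~\ref{secLin} contains three estimates for linear systems. In Section~\ref{secJac} we apply them to the Jacobian ring. Section~\ref{secSupp} deals with variations of small rank, and Section~\ref{secMon} contains the proof of Theorem~\ref{thmMain}. Examples and the remaining proofs are in Section~\ref{secMax}.

\section{Linear systems of small codimension}\label{secLin}
\begin{notation}
We put $s_a=\dim S_a$ and $D=d^{n+1}$. Constants implied by $O(\cdot)$ depend only on $n$. For subspaces $K\subset S_a$ and $L\subset S_b$ we write $KL\subset S_{a+b}$ for the span of the products.
\end{notation}

\begin{lemma}\label{lemProd}
Let $a,b\geq1$, and let $K\subset S_a$ and $L\subset S_b$ be subspaces. Then
\[\codim KL\leq (3+2b/a)^{n+2}\codim K+(3+2a/b)^{n+2}\codim L.\]
\end{lemma}
\begin{proof}
Let $x^\gamma$ be a monomial of degree $a+b$. Round each of the numbers $a\gamma_i/(a+b)$ up or down to an integer $\alpha_i$, in such a way that $\sum\alpha_i=a$. This gives a factorization $x^\gamma=x^\alpha x^\beta$ with
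\[|\alpha_i-a\gamma_i/(a+b)|<1,\qquad |\beta_i-b\gamma_i/(a+b)|<1.\]
Each $\alpha$ therefore comes from at most $(3+2b/a)^{n+2}$ monomials $x^\gamma$, and each $\beta$ from at most $(3+2a/b)^{n+2}$. Fix a monomial order. If $x^\alpha$ is an initial monomial of $K$ and $x^\beta$ is one of $L$, then $x^\gamma$ is an initial monomial of $KL$. Counting the remaining monomials gives the bound.
\end{proof}

Let $\lambda$ be a linear form on $S_e$. Define the ideal $I(\lambda)$ by
\[I(\lambda)_a=\{g\in S_a\mid \lambda(gS_{e-a})=0\},\]
and let $h_\lambda(a)=\codim I(\lambda)_a$. This is the rank of the pairing $S_a\times S_{e-a}\to\C$ given by $\lambda$, so $h_\lambda(a)=h_\lambda(e-a)$. If $\lambda(KL)=0$ for subspaces $K\subset S_a$ and $L\subset S_{e-a}$, then
\begin{equation}\label{eqRank}
h_\lambda(a)\leq\codim K+\codim L.
\end{equation}

\begin{corollary}\label{corGor}
Let $\Lambda>0$ and suppose that $\min(a,e-a)\geq e/\Lambda>0$. Then $h_\lambda(i)\leq(3+2\Lambda)^{n+2}h_\lambda(a)$ for all $i$.
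\end{corollary}
\begin{proof}
By symmetry we may assume that $a\leq e/2\leq i\leq e$ and $a<i$. Then $I(\lambda)_i$ contains $I(\lambda)_aS_{i-a}$, and Lemma~\ref{lemProd} applies.
\end{proof}

The next lemma is a coarse form of Green's hyperplane restriction theorem \cite{GreenHP}. For $A\subset S_m$ and $u\in S_k$ let $(A:u)=\{g\in S_{m-k}\mid ug\in A\}$.

\begin{lemma}\label{lemRes}
Let $A\subset S_m$ be a subspace, let $n+1<k\leq m$, and let $\ell$ be a general linear form. If $(A:\ell^k)\neq0$ then
\[\bigl(\dim (A:\ell^k)\bigr)^{\frac1{n+1}}+\frac{k-n-1}{((n+1)!)^{\frac1{n+1}}}\leq(\dim A)^{\frac1{n+1}}.\]
\end{lemma}
\begin{proof}
Choose general coordinates with $\ell=x_{n+1}$. The set $P$ of initial monomials of $A$ is then strongly stable \cite[Theorems 15.20 and 15.23]{Eis}. Let $P'$ be the set of initial monomials of $(A:\ell^k)$. We have $x_{n+1}^kP'\subset P$, so by strong stability $\mu P'\subset P$ for every monomial $\mu$ of degree $k$.

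View $P$ and $P'$ as subsets of $\Z^{n+1}$ by recording the exponents of $x_0,\dots,x_n$. Let $\Delta\subset\mathbf{R}^{n+1}$ be the standard simplex and $Q=[0,1)^{n+1}$. Rounding down a point of $Q+(k-n-1)\Delta$ gives a lattice point of $k\Delta$. Hence
\[(P'+Q)+(k-n-1)\Delta\subset P+Q.\]
The claim is now the Brunn--Minkowski inequality.
\end{proof}

\section{The Jacobian ring}\label{secJac}
From here until the proof of Theorem~\ref{thmMain} we assume that $d$ is large with respect to $n$.

Let $f\in U$, let $J$ be the ideal generated by the partial derivatives $\partial_if$, and let $R=S/J$. The partials form a regular sequence. Hence they have no nonzero syzygy with coefficients of degree less than $d-1$, and $R$ is Artinian Gorenstein of socle degree $\sigma=(n+2)(d-2)$. Put
\[m=d-n-2,\qquad E_q=R_{m+qd},\qquad E=E_0\oplus\dots\oplus E_n.\]
Note that $E_0=S_m$ and $E_{n+1}=0$, and that $\dim E/D$ tends to $1$.

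We recall Griffiths' description of $H_f$, see \cite[Chapter 6]{VoiBook}. Let $\Omega$ be the standard generator of $H^0(\Omega^{n+1}_{\Ps^{n+1}}(n+2))$. For $k\geq 1$, the classes $\Res(P\Omega/f^k)$ with $P\in S_{kd-n-2}$ span $F^{n+1-k}H_f$. For $P\in S_{kd-n-1}$ one has
\begin{equation}\label{eqExact}
k\Res\frac{P\,\partial_if\;\Omega}{f^{k+1}}=\Res\frac{\partial_iP\;\Omega}{f^k}.
\end{equation}
The residues give isomorphisms $H_f^{n-q,q}\cong E_q$. After rescaling them, the Higgs operator $\theta(g):H^{n-q,q}_f\to H^{n-q-1,q+1}_f$ of a tangent vector $g\in S_d$ is multiplication by $g$.

Our first estimate says that there are few zero divisors near $E_0$.

\begin{lemma}\label{lemZero}
Let $0\leq k\leq d/8$. Let $M\subset S_{m+k}$ and $K\subset S_{d-k}$ be subspaces with $KM\subset J$, and let $\rho=\codim K$. Then
\[\dim M=O\bigl((k+\rho/d^n)^{n+1}\bigr).\]
\end{lemma}
\begin{proof}
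Let $\varphi\in M$. By Gorenstein duality, $(J:\varphi)=I(\lambda)$ for a linear form $\lambda$ on $S_e$, where $e=\sigma-m-k$. We have $h_\lambda(d-k)\leq\rho$ and $e-(d-k)=nd-n-2$. Put $a=\lfloor d/8\rfloor$. By Corollary~\ref{corGor}, the space $(J:\varphi)_a$ has codimension $O(\rho)$ in $S_a$. If it is zero for some $\varphi$, then $D=O(\rho)$ and there is nothing to prove. So assume that it is always nonzero.

For a nonzero $u\in(J:\varphi)_a$ write $u\varphi=\sum b_i\partial_if$ and put $\xi_\varphi=(b_i/u)_i$. This is a vector of homogeneous rational functions of degree $k-n-1$. Any such vector $\xi$ which satisfies $\sum\xi_i\partial_if=0$ and has a common denominator of degree at most $3a$ is zero, because clearing the denominator gives a syzygy of degree less than $d-1$. It follows that $\xi_\varphi$ is independent of $u$ and depends linearly on $\varphi$. The map $\varphi\mapsto\xi_\varphi$ is injective, since $\varphi=\sum(\xi_\varphi)_i\partial_if$.

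Let $v$ be the least common denominator of $\xi_\varphi$ and let $\delta=\deg v$. Then $v$ divides every element of $(J:\varphi)_a$, so $s_a-s_{a-\delta}=O(\rho)$. The differences $s_i-s_{i-1}$ increase with $i$, so $s_a-s_{a-\delta}\geq\delta s_a/(a+1)$. Hence $\delta=O(\rho/d^n)$.

For general $\varphi\in M$, the polynomial $v$ is a common denominator for all $\xi_\psi$ with $\psi\in M$. Thus $\psi\mapsto v\xi_\psi$ embeds $M$ in $(S_{\delta+k-n-1})^{n+2}$. This space has dimension at most $(n+2)(\delta+k)^{n+1}$.
\end{proof}

Let $T\subset S_d$ be a subspace. A \emph{$T$-submodule} of $E$ is a graded subspace $E'=\bigoplus E'_q$ with $TE'_q\subset E'_{q+1}$ for all $q$.

\begin{lemma}\label{lemProp}
If $E'$ is a $T$-submodule of $E$, then $\codim E'=O(\codim T+\codim E'_0)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemProd} to $T$ and the preimage of $E'_q$ in $S$. This gives $\codim E'_{q+1}=O(\codim T+\codim E'_q)$ for $0\leq q<n$.
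\end{proof}

\begin{proposition}\label{prpSplit}
For every $\eta>0$ there is an $\epsilon_1>0$ such that the following holds for all sufficiently large $d$ and all $f\in U$. Let $T\subset S_d$ have codimension at most $\epsilon_1D$, and suppose that $E$ is a direct sum of $T$-submodules. Then one of the summands has codimension at most $\eta D$ in $E$.
\end{proposition}
\begin{proof}
Fix $0<\eta'<1/3$. We first show that, for $\epsilon_1$ small, there is no decomposition $S_m=A\oplus B$ with
\[TA\cap TB\subset J,\qquad \dim A\geq\eta's_m,\qquad\dim B\geq\eta's_m.\]
Suppose there is one. Let $0<\kappa<1/8$, put $k=\lfloor\kappa d\rfloor$, and assume $\epsilon_1\leq\kappa$. Take $u=\ell^k$ with $\ell$ general, and take $v\in S_k$ coprime to $u$. Put
\[K=(T:u)\cap(T:v)\subset S_{d-k},\qquad M=(uA+vA)\cap(uB+vB)\subset S_{m+k}.\]
Then $\codim K\leq2\kappa D$ and $KM\subset TA\cap TB\subset J$. Lemma~\ref{lemZero} gives $\dim M=O(\kappa^{n+1}D)$.

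Since $u$ and $v$ are coprime, we have $uA\cap vA\subset uv(A:u)$. Hence $\dim(uA+vA)\geq2\dim A-\dim(A:u)$, and likewise for $B$. The sum of $uA+vA$ and $uB+vB$ is $uS_m+vS_m$, which has dimension $2s_m-s_{m-k}$. We conclude that
\begin{equation}\label{eqColon}
\dim(A:u)+\dim(B:u)\geq s_{m-k}-\dim M.
\end{equation}
Write $\dim A=a^{n+1}s_m$ and $\dim B=b^{n+1}s_m$, so that $a^{n+1}+b^{n+1}=1$. Divide (\ref{eqColon}) by $s_m$ and use Lemma~\ref{lemRes}. With $x_+=\max(x,0)$ we get
\[(a-\kappa)_+^{n+1}+(b-\kappa)_+^{n+1}\geq(1-\kappa)^{n+1}-O(\kappa^{n+1})-o(1),\]
where $o(1)$ tends to zero as $d\to\infty$. For $0\leq x\leq1$ we have
\[(x-\kappa)_+^{n+1}=x^{n+1}-(n+1)\kappa x^n+O(\kappa^2).\]
Since $n+1\geq2$, it follows that $a^n+b^n-1\leq O(\kappa)$ for $d$ large with respect to $\kappa$. On the other hand,
\[a^n+b^n-1=a^n(1-a)+b^n(1-b)\]
is bounded below by a positive constant depending only on $\eta'$ and $n$. This is a contradiction when $\kappa$ is small.

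Now consider the degree zero parts of the given summands. We have shown that no partial sum of them has dimension between $\eta's_m$ and $(1-\eta')s_m$. As $\eta'<1/3$, a single one has dimension greater than $(1-\eta')s_m$. By Lemma~\ref{lemProp} the corresponding summand has codimension $O((\epsilon_1+\eta')D)$. It remains to choose $\eta'$, and then $\epsilon_1$, small enough.
\end{proof}

\section{Variations of small rank}\label{secSupp}
Let $\beta$ be a flat section of $H_\C$ over an open subset of $U$. For $f$ in this subset and $k\geq1$, define a linear form $\lambda_k$ on $S_{kd-n-2}$ by
\[\lambda_k(P)=\langle\beta,\Res(P\Omega/f^k)\rangle.\]
It depends holomorphically on $f$. Its derivative in the direction $g\in S_d$ is
\begin{equation}\label{eqDer}
(\partial_g\lambda_k)(P)=-k\lambda_{k+1}(gP).
\end{equation}

The ideals $I(\lambda_k)$ were studied by Otwinowska \cite{OtwVar}, building on \cite{VoiCon, OtwBig}. She proved that $\beta$ is a combination of algebraic classes if it stays in $F^p$, with $1\leq p\leq n/2$, along a locus of codimension at most $bd^p/p!$, and $d$ exceeds a certain polynomial in $b$. We need a larger range. The identity (\ref{eqOtw}) below and the use of the Taylor series of the periods are taken from her paper. Lemma~\ref{lemProd} takes the place of her regularity estimates.

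\begin{theorem}\label{thmSupp}
There is an $\epsilon_0>0$, depending only on $n$, with the following property. Let $n/2<j\leq n$, and let $Y$ be a complex submanifold of the domain of $\beta$ of codimension $c\leq\epsilon_0d^{j+1}$. Assume that $\beta\in F^1H$ along $Y$, and that the functions $h_{\lambda_1},\dots,h_{\lambda_{n+2}}$ are the same at all points of $Y$. Then for every $f\in Y$ the class $\beta$ is supported on an algebraic subset of $X_f$ of dimension at most $j-1$.
\end{theorem}
\begin{proof}
Let $T$ be the tangent space of $Y$ at $f$, and put $X=X_f$.

\emph{Step 1: all values of $h_{\lambda_k}$ are $O(c)$, for $k\leq n+2$.} We have $\lambda_1=0$ along $Y$, since $F^1H$ is orthogonal to $F^nH$. Assume the claim for some $k\leq n+1$. Write $kd-n-2=a+a'$ with $|a-a'|\leq1$. The spaces $I(\lambda_k)_a$ and $I(\lambda_k)_{a'}$ form holomorphic vector bundles on $Y$. For local sections $u$ and $u'$ of these bundles, $\lambda_k(uu')$ vanishes identically. Differentiate in the direction $g\in T$. The terms $\lambda_k(u'\partial_gu)$ and $\lambda_k(u\partial_gu')$ vanish by the definition of $I(\lambda_k)$. So (\ref{eqDer}) gives
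\begin{equation}\label{eqOtw}
\lambda_{k+1}\bigl(T\cdot I(\lambda_k)_a\cdot I(\lambda_k)_{a'}\bigr)=0.
\end{equation}
By Lemma~\ref{lemProd} and (\ref{eqRank}) we get $h_{\lambda_{k+1}}(d)=O(c)$. Corollary~\ref{corGor} now gives the claim for $k+1$.

\emph{Step 2: a small base locus.} Let $\delta=\lfloor d/2\rfloor$. Let $\fa$ be the ideal generated by $I(\lambda_{n+2})_\delta$, and let $W=V(\fa)$. For $\epsilon_0$ small, Step~1 shows that $\codim\fa_\delta<\binom{\delta+j+1}{j+1}$. So $\fa_\delta$ contains a nonzero polynomial in any $j+2$ independent linear forms. In other words, every linear projection onto $\Ps^{j+1}$ maps $W$ into a hypersurface of degree $\delta$. Taking a general projection, we see that $\dim W\leq j$ and that each $j$-dimensional component of $W$ has degree at most $\delta<d$. Since $j>n/2$, the Lefschetz hyperplane theorem shows that the degree of every $j$-dimensional subvariety of $X$ is divisible by $d$. Hence $\dim(X\cap W)\leq j-1$.

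\emph{Step 3: $\lambda_{n+1+i}$ vanishes on $\fa^i$ for all $i\geq1$.} For $i=1$ this is the definition of $\fa$. Assume it for $i$. The form $\lambda_{n+2+i}$ has to be tested on elements $uP$, where $u$ is a product of $i+1$ elements of $\fa_\delta$ and
\[\deg P=(n+2+i)d-n-2-(i+1)\delta>\sigma.\]
Such a $P$ lies in $J$, say $P=\sum P_l\,\partial_lf$. By (\ref{eqExact}),
\[(n+1+i)\lambda_{n+2+i}(uP)=\sum_l\lambda_{n+1+i}\bigl(\partial_l(uP_l)\bigr).\]
The right hand side vanishes because $\partial_l(uP_l)\in\fa^i$.

\emph{Step 4: $\beta$ is invariant along a linear system.} Let $g\in\fa_d$ and $P\in S_{(n+1)d-n-2}$. By (\ref{eqDer}), the $i$-th derivative at $t=0$ of
\[\langle\beta,\Res(P\Omega/(f+tg)^{n+1})\rangle\]
is a multiple of $\lambda_{n+1+i}(g^iP)$. By Step~3 it is zero for all $i\geq1$. So these periods are constant near $f$ on the connected manifold $L=(f+\fa_d)\cap U$, and they remain constant under analytic continuation in $L$. The classes $\Res(P\Omega/f^{n+1})$ span $H_f$. Therefore $\beta$ is invariant under $\pi_1(L,f)$.

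\emph{Step 5: the support.} Let $\cX\subset\Ps^{n+1}\times(f+\fa_d)$ be the universal hypersurface. Let $\cX_L$ be its part over $L$, and let $\cX'$ be its part over $\Ps^{n+1}\setminus W$. Then $\cX'$ is a bundle of affine spaces over $\Ps^{n+1}\setminus W$. The open set $\cX_L\cup\cX'$ is smooth and irreducible. Choose a smooth compactification of it. By the global invariant cycle theorem \cite[4.1.1]{HodgeII}, $\beta$ is the restriction of a class on this compactification. The restriction of that class to $\cX'$ lies in the lowest weight part of $H^n(\cX')=H^n(\Ps^{n+1}\setminus W)$. This part is the image of $H^n(\Ps^{n+1})$ \cite[3.2.17]{HodgeII}.

Thus $\beta$ agrees on $X\setminus W$ with a class coming from $\Ps^{n+1}$. If $n$ is odd the latter class is zero. If $n$ is even it is supported on a linear section of $X$ of dimension $n/2\leq j-1$. Step~2 completes the proof.
\end{proof}

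\begin{corollary}\label{corSmall}
Let $Z$ be a family, let $B\subset H|_Z$ be a rational subvariation, and let $n/2<j\leq n$. Assume that $\codim Z+\rank B\leq\epsilon_0d^{j+1}$. Then for $f$ in a dense analytic open subset of $Z$, the fibre $B_f$ is supported on an algebraic subset of dimension at most $j-1$. In particular, $B^{p,q}=0$ for $p\geq j$.
\end{corollary}
\begin{proof}
Trivialize the local system $B_\C$ over a small open set $Z_0\subset Z$, with fibre $B_0$. Let $\cF\subset Z_0\times B_0$ be the total space of $F^1B$, and let $\pi:\cF\to B_0$ be the projection. Let $\cF^\circ\subset\cF$ be the dense open subset on which the rank of $d\pi$ and the finitely many ranks $h_{\lambda_k}(a)$, $k\leq n+2$, are maximal.

The fibre of $\pi$ through a point $(f,\beta)\in\cF^\circ$ is, near this point, a submanifold $Y$ of $Z_0$ of codimension at most $\rank B$. It satisfies the assumptions of Theorem~\ref{thmSupp}. So $\beta$ is supported in dimension at most $j-1$ on $X_f$.

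For $f$ in the image of $\cF^\circ$, these classes $\beta$ span $F^1B_f$. The space of classes supported on a given subset is stable under complex conjugation, and $B_f\otimes\C=F^1B_f+\overline{F^1B_f}$. This proves the first assertion. A class supported in dimension at most $j-1$ has only components of type $(p,q)$ with $p,q\leq j-1$, by \cite[8.2.8]{HodgeIII}.
\end{proof}

\section{The monodromy group}\label{secMon}
Let $Z$ be a family of codimension $c\leq\epsilon D$. Fix $f\in Z$ and let $T\subset S_d$ be the tangent space of $Z$ at $f$. We identify $H_f\otimes\C$ with $E$. Let $\omega$ be the operator which acts as $p$ on $H_f^{p,q}$, and let $\fg\subset\End(E)$ be the complex Lie algebra of $G_Z$. We use the following standard facts:
\begin{equation}\label{eqFixed}
\fg\text{ is semisimple},\qquad\theta(T)\subset\fg,\qquad[\omega,\fg]\subset\fg.
\end{equation}
The first is \cite[4.2.9]{HodgeII}. For the other two, pass to a finite \'etale cover of $Z$ on which the monodromy lies in $G_Z$. By the theorem of the fixed part \cite[4.1.2]{HodgeII}, the invariants of $G_Z$ in each tensor space form a constant Hodge substructure. They are therefore preserved by $\omega$ and annihilated by $\theta(T)$. Finally, a semisimple group is the stabilizer of its tensor invariants. See also \cite{And}.

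Every derivation of $\fg$ is inner. So $\omega=\omega_0+z$, where $\omega_0\in\fg$ is semisimple and $z$ is a semisimple operator commuting with $\fg$. By decomposing the eigenspaces of $z$, we write $E$ as a direct sum of irreducible $\fg$-modules which are stable under $\omega$. By (\ref{eqFixed}) these are $T$-submodules.

We fix a small $\eta>0$, depending only on $n$. It should satisfy $\eta\leq\epsilon_0/2$, $\eta D<\frac12\dim E$ and $\eta D\leq \frac12 s_m$, and one further condition which appears in Lemma~\ref{lemBig}. Let $\epsilon_1$ be the corresponding constant of Proposition~\ref{prpSplit}. We assume that $\epsilon\leq\min(\eta,\epsilon_1/2)$. By that proposition, one of the irreducible summands has codimension at most $\eta D$. Call it $A$.

\begin{lemma}\label{lemDec}
The space $A$ and its orthogonal complement $B$ define rational subvariations of $H|_Z$, and $H|_Z=A\oplus B$.
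\end{lemma}
\begin{proof}
The module $A$ is the only irreducible submodule of dimension greater than $\frac12\dim E$. Since $G_Z$ is defined over $\Q$, so is $A$. For the same reason $A$ is preserved by the normalizer of $G_Z$. Hence it is preserved by the monodromy group, and by the operator $\omega$ at every point of $Z$. It is too large to be isotropic, so $A\cap A^\perp=0$ by irreducibility.
\end{proof}

Let $\fh$ be the image of $\fg$ in $\End(A)$. We also write $\theta(g)$ and $\omega_0$ for the images of these elements in $\fh$. Put $A_0=A\cap E_0$. This space has codimension at most $\eta D$ in $S_m$, and it is the eigenspace of $\omega_0$ on $A$ with the largest eigenvalue.

\begin{lemma}\label{lemBig}
If $\eta$ is small enough then the image of $T$ in $\fh$ has dimension at least $s_d/2$.
\end{lemma}
\begin{proof}
An element of the kernel annihilates $A_0S_{\sigma-d-m}$ in $R$. By Lemma~\ref{lemProd} this space has codimension $O(\eta D)$ in $S_{\sigma-d}$. By Gorenstein duality the kernel has dimension at most $O(\eta D)+\dim J_d$. Now use that $\dim J_d\leq(n+2)^2$ and $\dim T\geq s_d-\eta D$.
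\end{proof}

From now on $\eta$ and $\epsilon_1$ are fixed, so implied constants may depend on them.

\begin{lemma}\label{lemList}
Assume that $\fh$ is not $\mathfrak{so}(A)$ or $\mathfrak{sp}(A)$. Then $n\geq2$, and one of the following holds, where $W_1$, $W_2$ and $W$ are $\fh$-modules of dimension $O(\sqrt D)$.
\begin{enumerate}
\item $A=W_1\otimes W_2$.
\item $A$ is the nontrivial irreducible summand of $W\otimes W^*$, $\Sym^2W$ or $\bigwedge^2W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $\fh=\fh_1\oplus\fh_2$ is a sum of two nonzero ideals. Then $A=W_1\otimes W_2$ with $W_i$ a faithful irreducible $\fh_i$-module. Let $T'$ be the kernel of the map $T\to\fh_2$. Choose a basis $w_1,\dots,w_r$ of $W_2$ consisting of eigenvectors of $\omega_0$. We have $r\geq2$. The decomposition
\[E=B\oplus(W_1\otimes w_1)\oplus\dots\oplus(W_1\otimes w_r)\]
consists of $T'$-submodules of dimension at most $\frac12\dim E$. Proposition~\ref{prpSplit} implies that $\codim T'>\epsilon_1D$. So the image of $T$ in $\fh_2$ has dimension at least $\epsilon_1D/2$, and $(\dim W_2)^2\geq\epsilon_1D/2$. The same holds for $W_1$. Since $\dim A\leq D$, both factors have dimension $O(\sqrt D)$. Moreover, $\theta(T)$ acts nontrivially on both factors and lowers the eigenvalues of $\omega_0$. So $\omega_0$ has at least two eigenvalues on each factor, and at least three on $A$. Thus $n\geq2$.

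Suppose now that $\fh$ is simple. By Lemma~\ref{lemBig} it is a classical Lie algebra. Its standard module $W$ satisfies $(\dim W)^2\geq s_d/2$, so $\dim A=O((\dim W)^2)$. Up to duality, the nontrivial irreducible modules of a classical Lie algebra of large rank are $W$, the modules in (2), and modules of dimension at least a constant times $(\dim W)^3$. This follows from Weyl's dimension formula; compare \cite[Theorem 5.1]{Lue}. The module $A$ is self-dual. If $A=W$ then $\fh$ is $\mathfrak{so}(A)$ or $\mathfrak{sp}(A)$, which we excluded. So we are in case (2), and $\dim A\leq D$ gives $\dim W=O(\sqrt D)$. The self-dual modules in (2) are orthogonal. Hence $n$ is even.
\end{proof}

\begin{proposition}\label{prpClass}
If $\epsilon$ is small enough then $\fh$ equals $\mathfrak{so}(A)$ or $\mathfrak{sp}(A)$.
\end{proposition}
\begin{proof}
Otherwise Lemma~\ref{lemList} applies. In case (2) put $W_1=W$, and put $W_2=W^*$ or $W_2=W$, so that in all cases $A$ is a summand of $W_1\otimes W_2$. Let $W_i^+$ be the eigenspace of $\omega_0$ on $W_i$ with the largest eigenvalue.

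By Lemma~\ref{lemBig} we have $\omega_0\neq0$. If $A\subset\bigwedge^2W$ and $\dim W^+=1$, then $\dim A_0\leq\dim W$, which contradicts $\dim A_0\geq s_m/2$. In all other cases $A_0$ equals $W_1^+\otimes W_2^+$, $\Sym^2W^+$ or $\bigwedge^2W^+$. (A trivial summand has eigenvalue zero, so it does not contribute.) From $\dim A_0\geq s_m/2$ and $\dim W_i=O(\sqrt D)$ we get $\dim W_i^+\geq\tau_0\sqrt D$, for a constant $\tau_0>0$ depending only on $n$.

Let $0<\tau\leq\tau_0$ and $r=\lfloor\tau\sqrt D\rfloor$, and assume $\epsilon\leq\tau$. Choose subspaces $W_i'\subset W_i^+$ of dimension $r$, equal to each other in the symmetric and alternating cases. The image $M$ of $W_1'\otimes W_2'$ in $A_0\subset S_m$ has dimension at least $r(r-1)/2$. Put
\[K=\{g\in T\mid\theta(g)W_1'=0\text{ and }\theta(g)W_2'=0\}.\]
The codimension of $K$ in $S_d$ is at most $\epsilon D+r(\dim W_1+\dim W_2)=O(\tau D)$. We have $\theta(K)M=0$, that is, $KM\subset J$. Lemma~\ref{lemZero} with $k=0$ gives
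\[r(r-1)/2=O(\tau^{n+1}D).\]
The left hand side is asymptotic to $\tau^2D/2$. Since $n\geq2$, this is false for $\tau$ small and $d$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
For $c=0$ the monodromy is maximal and we take $B=0$. By decreasing $\epsilon$ we can force $c=0$ for any finite set of degrees. So we may assume that $d$ is large. Let $A$ and $B$ be as in Lemma~\ref{lemDec}.

By Proposition~\ref{prpClass} we have $\fg=\fh\oplus\fg'$, where $\fh$ is $\mathfrak{so}(A)$ or $\mathfrak{sp}(A)$ and $\fg'$ acts trivially on $A$. The algebra $\fh$ has no nontrivial module of dimension less than $\dim A$, so it acts trivially on $B$. This proves (1).

We have $c+\rank B\leq2\eta D\leq\epsilon_0D$. Corollary~\ref{corSmall} with $j=n$ shows that $B^{n,0}=0$, so $A_0=E_0$. Lemma~\ref{lemProp} then gives $\rank B\leq Cc$, which is (2). Finally, if $\epsilon\leq\epsilon_0/(1+C)$, then (3) follows from (2) and Corollary~\ref{corSmall}.
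\end{proof}

\begin{proof}[Proof of Corollary~\ref{corLow}]
Take $j=n$. For $n=1$ we get $B=0$. For $n=2$ the variation $B$ has type $(1,1)$, so it has finite monodromy and consists of divisor classes. A Hodge class on a very general member is fixed by $G_Z$, so $A$ contains none. Hence $A$ is the transcendental part.
\end{proof}

\section{The largest families}\label{secMax}
We first show that the exponents in Theorem~\ref{thmMain} cannot be improved.

\begin{example}\label{exCone}
Let $1\leq k<n/2$. Denote the variables by $x_0,\dots,x_{n-2k+1}$, $y_1,\dots,y_k$ and $z_1,\dots,z_k$. Let $f_0(x)$ define a smooth hypersurface $V$ of degree $d\geq n+2$ and dimension $n-2k$. Let
\[Z=\bigl(f_0+(y_1,\dots,y_k)_d\bigr)\cap U.\]
This family has codimension $\binom{d+j+1}{j+1}$, where $j=n-k$. Every member contains the cone $C_1=\{y=0,\ f_0=0\}$. The blow-up of $C_1$ along its vertex is a $\Ps^k$-bundle over $V$. Pulling back to this bundle and pushing forward gives a map $\Phi_1:H^{n-2k}(V)\to H^n(X_f)$ of type $(k,k)$, whose image is invariant under the monodromy.

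To see that $\Phi_1$ is injective, consider the smooth member
\[f=f_0+\sum_i y_i(z_i^{d-1}-y_i^{d-1}).\]
It also contains the cone $C_2=\{y=z,\ f_0=0\}$, which gives a second map $\Phi_2$. The two cones meet transversally in $X_f$, along $V$. Hence $\langle\Phi_1a,\Phi_2b\rangle=\langle a,b\rangle$ for all $a$ and $b$.

Applying $\Phi_1$ to a holomorphic form of top degree on $V$, we obtain a nonzero invariant class of type $(j,n-j)$. For large $d$ Theorem~\ref{thmMain} applies to $Z$, and this class lies in $B$. So $B^{j,n-j}\neq0$ occurs in codimension $O(d^{j+1})$, for every $j$ with $n/2<j<n$.
\end{example}

\begin{remark}\label{rmkHalf}
For $j=n$ the exponent is that of $\dim U$. The constant $\epsilon$ cannot exceed $1/(2(n+1)!)$. Indeed, for $d$ even, the smooth forms which are even in $x_0$ make up a family of about half the dimension of $U$. Its monodromy commutes with an involution, and for large $d$ both eigenspaces of this involution meet $H^{n,0}$. We have not tried to find the best $\epsilon$.
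\end{remark}

\begin{proof}[Proof of Theorem~\ref{thmLargest}]
The group $G_Z$ is contained in the Mumford--Tate group of a very general member of $Z$ \cite{And}. If $G_Z$ is maximal, then this member has the same Hodge tensors as a very general hypersurface. So the components of the tensorial Hodge locus do have non-maximal monodromy.

Now let $Z$ have non-maximal monodromy and suppose that $\codim Z\leq\epsilon d^{k+2}$, where $k=\lfloor n/2\rfloor$. Apply Theorem~\ref{thmMain} with $j=k+1$. We find that $B\neq0$, and that $B^{p,q}=0$ unless $p,q\leq k$.

If $n=2k+1$ this is a contradiction. Example~\ref{exCone} gives the required family for $k\geq1$, and for $k=0$ we take a point.

If $n=2k$ then $B$ consists of Hodge classes. So $Z$ lies in a component of the Noether--Lefschetz locus, the locus where $H_f$ contains a nonzero Hodge class. Otwinowska \cite{OtwHil, OtwBig} proved that for $d$ large every component of this locus has codimension at least $\binom{d+k}{k}-(k+1)^2$, with equality exactly for the locus of hypersurfaces containing a $k$-plane. This number is smaller than $\epsilon d^{k+2}$ for $d$ large. On the latter locus the class of the $k$-plane has a finite orbit, so the monodromy is not maximal. This proves (1).
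\end{proof}

\begin{proof}[Proof of Corollary~\ref{corInt}]
We recall \cite[Theorem 10.1]{LV}. Consider a smooth proper family with geometrically connected fibres over a smooth $\Z[1/\Sigma]$-scheme $Y$, with $Y_\C$ connected and with maximal monodromy on the primitive middle cohomology. Let $h^p$ be the Hodge numbers of the adjoint Hodge structure. Let $t(e)$ be the sum of the $e$ largest among the integers $p$, each counted $h^p$ times. If
\[\sum_{p>0}h^p\geq h^0+\dim Y_\C,\qquad\sum_{p>0}ph^p>t(h^0+\dim Y_\C)+t(\tfrac32h^0+\dim Y_\C),\]
then $Y(\Z[1/\Sigma])$ is not Zariski dense. By \cite[Proposition 10.2]{LV} these inequalities hold for the universal family of smooth hypersurfaces, when $n$ is large and $d$ is large with respect to $n$. They remain valid when $\dim Y_\C$ is decreased, because the first one keeps the arguments of $t$ in the range where $t$ is nondecreasing.

Let $Y'$ be an irreducible component of the Zariski closure of the integral points in $U/\C^*$. It is defined over $\Q$ and geometrically irreducible, and its integral points are dense. Take a resolution of singularities $Y\to Y'$ over $\Q$. After enlarging $\Sigma$, it extends to a proper morphism of models with $Y$ smooth. By properness the integral points of $Y$ are dense as well. So the family over $Y$ does not have maximal monodromy. Theorem~\ref{thmLargest}, applied to the preimage in $U$ of the smooth locus of $Y'$, gives the bound.
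\end{proof}

\end{document}
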